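# A linear bound for Burr's conjecture on oriented trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burr conjectured in 1980 that every digraph of chromatic number $2k$ contains every oriented tree with $k$ arcs. The best previous bound was $O(k\log k)$, even for paths. We prove that chromatic number $(4+o(1))k$ suffices. We also prove the conjecture exactly for all oriented paths, and asymptotically for all trees with no directed path of length at least $k/\log^3k$.

## 1. Introduction

G. Fan, Hong and Liu [6] proved the Erdős–Sós conjecture for spiders by embedding them at a prescribed root. The full conjecture was proved in 2026; see [10]. For digraphs, density can force only antidirected trees, because a complete bipartite graph oriented from one side to the other has no directed path of length two. For arbitrary orientations, the corresponding question concerns chromatic number, meaning that of the underlying graph.

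**Conjecture (Burr [5]).** Every digraph of chromatic number at least $2k$ contains every oriented tree with $k\ge1$ arcs.

This would be sharp, since a regular tournament on $2k-1$ vertices has no out-star with $k$ arcs. The case of tournaments is Sumner's conjecture, proved for large $k$ by Kühn, Mycroft and Osthus [8].

**Previous results.** Burr [5] showed that chromatic number $k^2$ suffices. This was improved to $k(k+1)/2+1$ by Addario-Berry, Havet, Linhares Sales, Reed and Thomassé [1], to $O(k^{3/2})$ by Bessy, Gonçalves and Reinald [4], and to $O(k\log k)$ by L. Fan, Lu and Chen [7]. For antidirected trees, the conjecture was settled by Riordan and Scott [10] and independently by Santos, Stein and Williams (see [7]).

A *block* of an oriented path is a maximal directed subpath. The conjecture was known for paths with at most three blocks [2, 4], and chromatic number $(t+3)(k+1)/2$ suffices for paths with $t$ blocks [4]. No linear bound was known for general oriented paths or for arborescences.

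**New results.**

**Theorem 1.** Every digraph of chromatic number at least $(4+o(1))k$ contains every oriented tree with $k$ arcs. In particular, there is an absolute constant $C$ such that chromatic number $Ck$ suffices for every $k\ge1$.

**Theorem 2.** Burr's conjecture holds for all oriented paths: every digraph of chromatic number at least $2k$ contains every oriented path with $k\ge1$ arcs.

Theorem 1 follows from a sharper statement. Let $T$ be an oriented tree with $k$ arcs. For an oriented path $P\subseteq T$, count the arcs of the forest $T-E(P)$ that lie on a directed path of length at least $k/\log^3k$ in that forest. Let $\lambda(T)$ be the minimum of this count over all $P$.

**Theorem 3.** For every $\varepsilon>0$ and all sufficiently large $k$, every oriented tree $T$ with $k$ arcs is contained in every digraph of chromatic number at least
$$(2+\varepsilon)k+2\lambda(T).$$

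Since $\lambda(T)\le k$, this implies Theorem 1, with Burr's bound covering small $k$. It also gives the conjectured bound asymptotically whenever $\lambda(T)=o(k)$. This includes:

- every orientation of every tree of diameter less than $k/\log^3k$, and hence of almost every labelled tree [9];
- almost every orientation of every tree, since a random orientation has, with high probability, no directed path longer than $3\log_2k$;
- every oriented caterpillar.

We do not prove the full conjecture. For trees that consist mostly of several very long directed paths, our bound is up to twice the conjectured one.

**Method.** We build the tree in pieces. For each piece we set aside a vertex set of small chromatic number, so that the piece can be attached at any remaining vertex. Attaching a single arc in this way can require $\Omega(\log k)$ colours [7], so we need larger pieces whose cost is proportional to their size. As in [4], the pieces are sets of leaves and paths.

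Section 3 treats paths. Where a path changes direction, a neighbour of either orientation lets us continue it, and this removes the logarithm. Section 4 extends the method of [7] to many leaves at once. What remains is the block where a path joins the rest of the tree, which is treated in Sections 5 and 6. An exchange argument reduces this problem to digraphs of bounded out-degree and digraphs whose strong components have small chromatic number. One construction then handles both.

## 2. Preliminaries

Digraphs are finite and loopless. Deleting one arc from each directed 2-cycle preserves the chromatic number, so we assume there are no such cycles. The words *neighbour* and *degree* refer to the underlying graph. We write $\chi(X)$ for the chromatic number of the subdigraph induced by $X$. The *length* of a path is its number of arcs.

Let $c(T)$ be the largest chromatic number of a digraph with no copy of $T$. It is unchanged when all arcs of $T$ are reversed, and it is $0$ when $T$ is a single vertex.

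We use three standard facts.

**(F1)** A digraph of maximum out-degree at most $d$ has chromatic number at most $2d+1$.

**(F2)** Every acyclic digraph has a *kernel*: a stable set containing an out-neighbour of every vertex outside it.

**(F3)** (Gallai–Hasse–Roy–Vitaver.) A digraph of chromatic number greater than $b$ has a directed path of length $b$. If the digraph is strongly connected, the first vertex of the path can be prescribed.

For the last assertion, take a spanning out-tree with the prescribed root that maximizes the sum of the depths. If $u\to v$ had equal depths, making $u$ the parent of $v$ would increase the sum. So depth is a proper colouring.

We also use Brouwer's fixed point theorem, Chernoff's bounds and the Lovász local lemma [3]. The general local lemma says the following about finitely many events determined by independent variables. Suppose there are numbers $x(E)\in[0,1)$ with
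$$\Pr(E)\le x(E)\prod_{E'}(1-x(E'))$$
for every event $E$, where $E'$ ranges over the other events sharing a variable with $E$. Then with positive probability no event occurs. In particular, this holds if each event has probability at most $p$ and shares a variable with at most $d$ others, where $ep(d+1)\le1$.

To process the strong components of a digraph *sinks first* means to order them so that every arc between two components points to the earlier one.

## 3. Oriented paths

Fix $b\ge1$, a digraph $D$ and a function $a:V(D)\to\{0,\dots,b-1\}$. A vertex $x$ is *$j$-good in $X$* if $D[X]$ contains a directed path $x=x_0\to\dots\to x_r$, with $r\ge0$, such that $r+a(x_r)=j$.

**Lemma 4.** There is a set $X$ with $\chi(X)\le2b$ such that every vertex outside $X$ has an out-neighbour that is $(b-1)$-good in $X$, or an in-neighbour that is $b$-good in $X$.

*Proof.* We grow $X$ from the empty set. Call $v\notin X$ *free* if it does not yet satisfy the conclusion. A vertex that stops being free never becomes free again.

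Every $x\in X$ has a *level* $h(x)$, and is either *finished* or on a *stack*. The stack is a directed path $s_1\to\dots\to s_m$ with $h(s_1)>\dots>h(s_m)$. To *push* $v$ means to add it to $X$ and to the end of the stack, with $h(v)=a(v)$.

If the stack is empty, push any free vertex, or stop if there is none. Otherwise put $x=s_m$ and make the first applicable move.

1. If $x$ has a finished out-neighbour of level $h(x)$, increase $h(x)$ by one.
2. If $x$ has a free out-neighbour $v$ with $a(v)\le h(x)$, push $v$.
3. Remove $x$ from the stack and declare it finished.

Complete each move of type 1 or 2 by scanning the stack from its end, increasing $h(s_i)$ by one whenever $h(s_i)=h(s_{i+1})$. This restores the strict inequalities. Levels of finished vertices never change.

After every move, each $x\in X$ with $h(x)>a(x)$ has an out-neighbour of level $h(x)-1$ that is either finished or the successor of $x$ on the stack. Indeed, this holds whenever $x$ has just been raised. If that out-neighbour is the successor of $x$ and is later raised, then $x$ is raised with it.

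Following these out-neighbours shows that $x$ is $h(x)$-good in $X$. So the levels are bounded and the process terminates. Each move raises each level by at most one, and $X$ only grows. Hence, at all times,
$$x\text{ is $j$-good in $X$ whenever }a(x)\le j\le h(x).\tag{1}$$

The final levels form a proper colouring of $D[X]$. To see this, consider an arc $x\to y$ of the final $D[X]$ at the moment when $x$ becomes finished. If $y$ is already finished, its level differs from $h(x)$, as move 1 does not apply. If $y$ is on the stack, its level exceeds $h(x)$. If $y$ is pushed later, then it is free now, and $a(y)>h(x)$ as move 2 does not apply.

Call a vertex *high* if its final level is at least $b-1$. The other vertices of $X$ need at most $b-1$ colours. Consider the moment just before a high vertex $v$ is pushed, and let $x$ be a high neighbour of $v$ that is already in $X$.

Suppose that $x$ is finished. By (1) it is $(b-1)$-good. As $v$ is free, the arc between them is $x\to v$. But $a(v)\le b-1\le h(x)$, so move 2 would have prevented $x$ from being finished.

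Hence $x$ is on the stack. Its current level is at most $b-1$, since otherwise it would be both $(b-1)$-good and $b$-good by (1), and $v$ would not be free. Stack levels are distinct, so there are at most $b$ such vertices $x$. The high vertices can therefore be coloured greedily with $b+1$ colours, and $\chi(X)\le(b-1)+(b+1)=2b$. ∎

Let $P=p_0p_1\dots p_m$ be an oriented path and write $P_j=p_0\dots p_j$. A vertex $v\notin Y$ *carries $P_j$ over $Y$* if some embedding of $P_j$ maps $p_j$ to $v$ and all other vertices into $Y$.

**Lemma 5.** Suppose that $p_e\dots p_m$ is the last block of $P$, where $e<m$. Every digraph $D$ has a set $Y$ with $\chi(Y)\le2e$ such that every vertex outside $Y$ carries $P_e$ or $P_{e+1}$ over $Y$.

*Proof.* We prove the conclusion successively for each index $e$ at which a block begins. For $e=0$, take $Y=\emptyset$.

Suppose that $Y$ works for $e$, and that $p_e\dots p_{e+b}$ is a block other than the last. Reversing both $D$ and $P$ if necessary, assume that $p_{e+b}\to\dots\to p_e$. Then $p_{e+b}\to p_{e+b+1}$.

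For $v\notin Y$, put $a(v)=0$ if $v$ carries $P_e$ over $Y$, and $a(v)=1$ otherwise. If $b=1$, set aside the vertices with $a(v)=1$, as they already carry $P_{e+b}$. Apply Lemma 4 to the remaining vertices of $D-Y$ to obtain $X$.

If $j\le b$, a vertex that is $j$-good in $X$ is the image of $p_j$ in a copy of $P_j$ inside $X\cup Y$. So a vertex outside $X\cup Y$ with a $(b-1)$-good out-neighbour carries $P_{e+b}$ over $X\cup Y$, and one with a $b$-good in-neighbour carries $P_{e+b+1}$. Since $\chi(X\cup Y)\le2(e+b)$, this set works for $e+b$. ∎

**Proof of Theorem 2.** Let $P=p_0\dots p_k$ have last block $p_e\dots p_k$, and put $b=k-e\ge1$. We may assume that $p_k\to\dots\to p_e$. Let $\chi(D)\ge2k$ and take $Y$ from Lemma 5. Then $\chi(D-Y)\ge2b>b$, so $D-Y$ contains a directed path $x_0\to\dots\to x_b$.

If $x_b$ carries $P_e$, this path completes a copy of $P$. Otherwise $x_b$ carries $P_{e+1}$, and $x_1\to\dots\to x_b$ completes a copy of $P$. ∎

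## 4. Attaching many leaves

The following weights, and the use of Brouwer's theorem together with the local lemma, come from Fan, Lu and Chen [7].

**Lemma 6.** Let $D$ have maximum out-degree at most $k$, where $k\ge1$, and let $r\ge2$. There are weights $w(v)>0$ with
$$\sum_{u:\,u\to v}w(u)<2k\,w(v)\quad\text{for every }v,\tag{2}$$
and induced subdigraphs $D_0,\dots,D_{r-1}$, such that:

- each vertex lies in exactly $r-1$ of the $D_i$;
- within a strong component of any $D_i$, the ratio of any two weights is less than $(2k)^{r-1}$.

*Proof.* Let $n_j(v)$ be the number of directed walks of length $j$ ending at $v$, and put $w(v)=\sum_{j\ge0}(2k)^{-j}n_j(v)$. The series converges because $n_j(v)\le|V(D)|k^j$. We have $w(v)=1+\frac1{2k}\sum_{u\to v}w(u)$, which gives (2).

Define the *rank* of $v$ as $\lfloor\log_{2k}w(v)\rfloor$. Let $D_i$ be induced by the vertices whose rank is not congruent to $i$ modulo $r$. By (2), rank decreases by at most one along an arc. So the ranks in a strong component of $D_i$ form an interval, which has at most $r-1$ elements. ∎

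**Lemma 7.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that the following holds for all $k\ge2$ and $\ell\ge1$. Every digraph $D$ has a set $W$ with
$$\chi(W)\le(2+\varepsilon)\ell+C_\varepsilon\log k$$
such that every vertex outside $W$ has at least $\ell$ out-neighbours in $W$ or more than $k$ out-neighbours in $D$.

*Proof.* By restricting to the vertices of out-degree at most $k$, we may assume that $D$ has maximum out-degree at most $k$. Fix $r\ge2$ and $0<\eta<1/2$ with $2(1+2\eta)r/(r-1)\le2+\varepsilon$. Put
$$s=\left\lceil\frac{\ell}{r-1}+C'\log k\right\rceil,$$
where $C'$ is large in terms of $r$ and $\eta$. Take $D_0,\dots,D_{r-1}$ from Lemma 6.

*Claim.* Every induced subdigraph $G$ of any $D_i$ has a set $W'$ that induces maximum out-degree at most $(1+2\eta)s$ and contains at least $s$ out-neighbours of every vertex of $G-W'$.

To prove this, process the strong components of $G$ sinks first, choosing vertices for $W'$. Let $C$ be the current component. By Lemma 6, its in-degrees and out-degrees are at most $\Delta=(2k)^r$. For $v\in C$, let $d_v$ be the number of out-neighbours of $v$ already chosen. For $p\in[0,1]^C$, put
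$$\mu_v(p)=d_v+\sum_{u\in C:\,v\to u}p_u.$$
The continuous map that replaces each $p_v$ by the point of $[0,1]$ nearest to $p_v+(1+\eta)s-\mu_v(p)$ has a fixed point $p$. At this point,
$$p_v<1\ \Rightarrow\ \mu_v(p)\ge(1+\eta)s,\qquad p_v>0\ \Rightarrow\ \mu_v(p)\le(1+\eta)s.$$

Choose each $v\in C$ independently with probability $p_v$. The total number $N_v$ of chosen out-neighbours of $v$ has mean $\mu_v(p)$. Call $v$ *bad* if $p_v<1$ and $N_v<s$, or if $p_v>0$ and $N_v>(1+2\eta)s$. By Chernoff's bounds, this event has probability at most $2e^{-\eta^2s/5}$. It shares a variable with at most $\Delta^2$ others. For large $C'$, the local lemma gives a choice with no bad vertex. Later components do not affect $N_v$, so the claim follows.

For $i=0,\dots,r-1$ in turn, apply the claim to $D_i-(W_0\cup\dots\cup W_{i-1})$ to obtain $W_i$. Let $W=\bigcup_iW_i$. Every vertex outside $W$ has at least $(r-1)s\ge\ell$ out-neighbours in $W$. By (F1), $\chi(W)\le r(2(1+2\eta)s+1)$, which gives the required bound. ∎

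An *out-leaf* is a leaf whose arc points towards it. The other leaves are *in-leaves*.

**Corollary 8.** Let $T$ have at most $k$ arcs, where $k\ge2$. If $T$ is obtained from a tree $T'$ by attaching $\ell$ out-leaves, or $\ell$ in-leaves, to vertices of $T'$, then
$$c(T)\le c(T')+(2+\varepsilon)\ell+C_\varepsilon\log k.$$

*Proof.* By symmetry, consider out-leaves. If $\chi(D)$ exceeds this bound and $W$ is given by Lemma 7, then $D-W$ contains $T'$. First embed in $W$ the leaves whose parents have at least $\ell$ out-neighbours in $W$. All other parents have out-degree greater than $k$, so their leaves can then be embedded greedily. ∎

## 5. Tame digraphs

A digraph $G$ is *$q$-tame* if there are an integer $g\ge1$ and an acyclic spanning subdigraph $\Sigma$ with the following property. For $U\subseteq V(G)$, put
$$Z(U)=\{v\in U: v\text{ has fewer than $g$ $\Sigma$-out-neighbours in }U\}.$$
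Then for every $U$ there is a set $H$, with $Z(U)\subseteq H\subseteq U$ and $\chi(G[H])\le q$, that contains a $\Sigma$-out-neighbour of every vertex of $U\setminus Z(U)$.

Every digraph of chromatic number at most $q$ is $q$-tame: let $\Sigma$ have no arcs, and take $H=U$. We will show that digraphs of bounded degree are tame with $q$ much smaller than the degree bound.

Given integer labels $\xi(v)$, call an arc $u\to v$ *descending* if $\xi(u)>\xi(v)$. The next proof uses the idea of a small fingerprint, familiar from the container method.

**Lemma 9.** Let $\Delta$ be sufficiently large. Every digraph $G$ of maximum degree at most $\Delta$ has a labelling such that every set $Z$ spanning no descending arc satisfies $\chi(Z)\le2\Delta^{0.7}$.

*Proof.* Choose the labels independently and uniformly from $\{1,\dots,r\}$, where $r=\lceil\Delta^{0.4}\rceil$.

Call a nonempty vertex set $\Phi$ *linked* if it is connected in the graph joining vertices at undirected distance at most three in $G$. A *candidate* for $\Phi$ is a vertex outside $\Phi$ with at least $\Delta^{0.6}/2$ neighbours in $\Phi$. There are at most $2\Delta^{0.4}|\Phi|$ candidates. A candidate is *predicted* if its label equals the least label of its out-neighbours in $\Phi$, or the greatest label of its in-neighbours in $\Phi$.

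For linked $\Phi$, let $E_\Phi$ be the event that at least $t=\Delta^{0.1}|\Phi|/3$ candidates are predicted. Given the labels on $\Phi$, candidates are predicted independently, each with probability at most $2/r$. So the conditional mean is at most $4|\Phi|$, and
$$\Pr(E_\Phi)\le(4e|\Phi|/t)^t\le e^{-t}=\theta^{2|\Phi|},\qquad\text{where }\theta=e^{-\Delta^{0.1}/6}.$$

The event $E_\Phi$ depends only on the labels of $\Phi$ and its neighbours, of which there are at most $(\Delta+1)|\Phi|$. A graph of maximum degree at most $d$ has at most $(ed)^s$ connected $s$-sets through a given vertex. Hence each label is involved in at most $(\Delta+1)(e\Delta^3)^s\le\Delta^{5s}$ events with $|\Phi|=s$.

Put $x(E_\Phi)=\theta^{|\Phi|}$. The sum of $x(E)$ over the events involving a given label is at most
$$\sum_{s\ge1}(\Delta^5\theta)^s\le\frac1{2(\Delta+1)}.$$
So the product of $1-x(E)$ over the events sharing a label with $E_\Phi$ is at least $e^{-|\Phi|}\ge\theta^{|\Phi|}$. By the local lemma, we can fix a labelling for which no $E_\Phi$ occurs.

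Let $Z$ span no descending arc. Repeatedly delete from $Z$ a vertex that has, among the remaining vertices, either fewer than $\Delta^{0.2}$ neighbours with its own label or fewer than $\Delta^{0.7}$ neighbours in total. Suppose that every vertex gets deleted. Colour greedily in reverse order, using one palette per label for deletions of the first kind and one further palette for the rest. This gives
$$\chi(Z)\le r\lceil\Delta^{0.2}\rceil+\lceil\Delta^{0.7}\rceil\le2\Delta^{0.7}.$$

Otherwise, let $Z'$ be a connected component of what remains. Sample its vertices independently with probability $\Delta^{-0.1}$. Say that $v\in Z'$ *fails* if it has no sampled neighbour with its own label, or has fewer than $\Delta^{0.6}/2$ sampled neighbours. This has probability at most $e^{-\Delta^{0.1}}+e^{-\Delta^{0.6}/8}\le\Delta^{-2}$. Add to the sample all neighbours in $Z'$ of failing vertices. By taking expectations, we find a set $\Phi\subseteq Z'$ with $|\Phi|\le2\Delta^{-0.1}|Z'|$ for which no vertex of $Z'$ fails.

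Since $Z'$ is connected and each of its vertices has a neighbour in $\Phi$, the set $\Phi$ is linked. Every $v\in Z'\setminus\Phi$ is a candidate. Its out-neighbours in $\Phi$ have labels at least $\xi(v)$, its in-neighbours in $\Phi$ have labels at most $\xi(v)$, and some neighbour in $\Phi$ has label exactly $\xi(v)$. So $v$ is predicted. But
$$|Z'\setminus\Phi|\ge(\Delta^{0.1}/2-1)|\Phi|\ge\Delta^{0.1}|\Phi|/3,$$
so $E_\Phi$ occurs, a contradiction. ∎

**Lemma 10.** Let $k$ be sufficiently large and let $D$ have maximum out-degree at most $k$. Then $V(D)$ can be partitioned into two sets, each inducing a digraph whose strong components are $k^{0.95}$-tame.

*Proof.* Apply Lemma 6 with $r=2$, so that $V(D_0)$ and $V(D_1)$ partition $V(D)$. Let $C$ be a strong component of $D_0$ or $D_1$. Split $C$ into at most $\lceil\log_2(2k)\rceil$ parts, in each of which the ratio of any two weights is less than two. By (2), each part induces in-degrees less than $4k$, and hence maximum degree at most $\Delta=5k$.

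Label each part by Lemma 9. Let $\Sigma$ consist of the descending arcs inside the parts, and put $g=\lceil\Delta^{0.2}\rceil$. Then $\Sigma$ is acyclic.

Let $U\subseteq C$, and let $U'$ be its intersection with one part. By (F1) applied to $\Sigma$, the set $Z(U)\cap U'$ splits into at most $2g-1$ sets with no descending arc. Its chromatic number is therefore at most $4g\Delta^{0.7}\le5\Delta^{0.9}$.

Choose $R\subseteq U'$ by sampling vertices independently with probability $\Delta^{-0.1}$. Call $v\in U'$ *bad* if it has more than $2\Delta^{0.9}$ neighbours in $R$, or if $v\notin Z(U)$ and $v$ has no $\Sigma$-out-neighbour in $R$. This event has probability at most $e^{-\Delta^{0.9}/3}+e^{-\Delta^{0.1}}$, and shares a variable with at most $\Delta^2$ others. By the local lemma, some $R$ leaves no vertex bad. Then $\chi(R)\le2\Delta^{0.9}+1$.

Let $H$ be the union of $Z(U)$ and these sets $R$ over all parts. It contains the required out-neighbours, and
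$$\chi(H)\le8\Delta^{0.9}\lceil\log_2(2k)\rceil\le k^{0.95}.\qquad∎$$

## 6. Attaching a directed path

The next construction repeatedly removes a stable set from an acyclic set and then refills the acyclic set. This idea is due to Bessy, Gonçalves and Reinald [4], in whose argument the last acyclic set costs about $k$ colours. Tameness lets us reduce this cost to $q$.

**Lemma 11.** Let $b\ge1$, and suppose that every strong component of $G$ is $q$-tame. Then there is a set $X$ with $\chi(X)\le b+q$ such that every vertex outside $X$ starts a directed path of length $b$ whose other vertices lie in $X$.

*Proof.* Process the strong components sinks first. We maintain disjoint sets $L_0,\dots,L_{b-1},H$ of processed vertices such that:

- **(a)** each $L_t$ is stable, and for $t\ge1$ every vertex of $L_t$ has an out-neighbour in $L_{t-1}$;
- **(b)** every processed vertex outside $\bigcup_tL_t$ starts a directed path to $L_{b-1}$ whose internal vertices lie in $H$;
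- **(c)** $\chi(H)\le q$.

At the end, $X=H\cup\bigcup_tL_t$ is as required: extend the path in (b) down to $L_0$ using (a), and keep its first $b$ arcs.

Let $C$ be the next component, with $g$, $\Sigma$ and $Z(\cdot)$ given by tameness. Vertices of $C$ with an out-neighbour in the current $H\cup L_{b-1}$ already satisfy (b). Let $U_0$ be the set of the other vertices of $C$. For $v\in U_0$, let $a(v)$ be one more than the largest $t$ such that $v$ has an out-neighbour in the current $L_t$, or $0$ if there is no such $t$. Thus $a(v)\le b-1$.

To *complete* an acyclic set $A$ inside a set $Z\supseteq A$, repeatedly add a vertex of $Z\setminus A$ that has no out-neighbour in the current $A$. The resulting set is acyclic and contains an out-neighbour of every other vertex of $Z$.

Obtain $A_0$ by completing $\emptyset$ inside $Z(U_0)$. For $t=0,\dots,b-1$:

- let $K_t$ be a kernel of the acyclic digraph induced by $\{v\in A_t:a(v)\le t\}$;
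- put $U_{t+1}=U_t\setminus K_t$;
- obtain $A_{t+1}$ by completing $A_t\setminus K_t$ inside $Z(U_{t+1})$.

The last step makes sense because $Z(U_t)\setminus K_t\subseteq Z(U_{t+1})$. We claim that
$$\text{every $v\in A_{t+1}$ has $a(v)\ge t+1$ or has an out-neighbour in $K_t$.}\tag{3}$$
For $v\in A_t\setminus K_t$, this follows from the choice of the kernel. Any other $v\in A_{t+1}$ was added during completion, so it has no out-neighbour in $A_t\setminus K_t$. If $v\in Z(U_t)$, then it has an out-neighbour in $A_t$, which must lie in $K_t$. If $v\notin Z(U_t)$, then it entered $Z(U_{t+1})$ by losing a $\Sigma$-out-neighbour, which again lies in $K_t$. This proves (3).

Add $K_t$ to $L_t$ for each $t$. A vertex $v\in K_t$ has $a(v)\le t$, so it has no out-neighbour in the old $L_t$. No arc enters $C$ from an earlier component. Hence $L_t$ remains stable. If $t\ge1$, then (3) shows that $a(v)=t$ or that $v$ has an out-neighbour in $K_{t-1}$. In both cases $v$ has an out-neighbour in $L_{t-1}$. This proves (a).

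Apply tameness to $U_b$ to obtain a set $H_C$, and add it to $H$. Since $H_C\subseteq U_0$, no arc joins it to the old $H$. This proves (c).

Finally, let $v\in U_b$. Starting at $v$, follow $\Sigma$-arcs into $H_C$ until first reaching $Z(U_b)$, possibly after no steps. This gives a path because $\Sigma$ is acyclic. At most one further arc leads to $A_b\subseteq Z(U_b)\subseteq H_C$. Since $a<b$, by (3) one more arc leads to $K_{b-1}$. This proves (b). ∎

We now pass to arbitrary digraphs by an exchange argument.

**Lemma 12.** Let $k$ be sufficiently large and let $b\ge1$. Every digraph $D$ has a set $X$ with
$$\chi(X)\le4b+2k^{0.95}$$
and the following property. For every $S\subseteq V(D)\setminus X$ with $|S|\le k$ and every $v\in S$, there is a directed path of length $b$ that starts at $v$ and has no other vertex in $S$.

*Proof.* Choose $A\subseteq V(D)$ of maximum cardinality such that every strong component of $D[A]$ has chromatic number at most $b$. These components are $b$-tame. Put $F=V(D)\setminus A$, and let $F_0$ be the set of vertices of $F$ with at most $k$ out-neighbours in $F$. Partition $F_0$ into $F_1$ and $F_2$ by Lemma 10.

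Apply Lemma 11 to $D[A]$, $D[F_1]$ and $D[F_2]$, and let $X$ be the union of the three resulting sets. Then $\chi(X)\le2b+2(b+k^{0.95})$.

Let $S$ and $v$ be as in the statement. If $v\in A\cup F_0$, Lemma 11 gives the path. Otherwise $v$ has more than $k$ out-neighbours in $F$. Let $Q$ be the set of those that lie outside $S$. Then
$$|Q|>k-|S\cap F|\ge|S\cap A|,$$
so $A'=(A\setminus S)\cup Q$ is larger than $A$. Hence $D[A']$ has a strong component $C$ of chromatic number greater than $b$.

The component $C$ is not contained in $A$, so it contains a vertex $u\in Q$. By (F3), $u$ starts a directed path of length $b$ in $C$. This path avoids $S$. Prepend the arc $v\to u$ and keep the first $b$ arcs. ∎

## 7. Proof of Theorem 3

Fix an absolute constant $\gamma$ such that, for $\varepsilon=\ell=1$, the bound in Lemma 7 is at most $\gamma\log k$.

**Lemma 13.** Let $k$ be sufficiently large and let $T$ have at most $k$ arcs. Suppose that $T$ is obtained from a tree $T'$ and an oriented path $P=p_0\dots p_m$ by identifying $p_m$ with a vertex of $T'$. If the last block of $P$ has length $b\ge1$, then
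$$c(T)\le c(T')+2(m-b)+\min\{4b+3k^{0.95},\ \gamma b\log k\}.$$

*Proof.* Put $e=m-b$. We may assume that $p_m\to\dots\to p_e$. Let $T''=T-\{p_0,\dots,p_e\}$. We first show that
$$c(T)\le c(T'')+2e+\gamma\log k.\tag{4}$$

Let $\chi(D)$ exceed the right side of (4), and take $Y$ from Lemma 5. Let $B$ be the set of vertices outside $Y$ that carry $P_e$ over $Y$. Apply Lemma 7 to $D[B]$, with $\varepsilon=\ell=1$, to obtain $W\subseteq B$. Then $D-Y-W$ contains a copy of $T''$. Let $y$ be the image of $p_{e+1}$.

If $y\notin B$, then $y$ carries $P_{e+1}$ over $Y$, which completes $T$. If $y\in B$, then $y$ has an out-neighbour in $W$ or more than $k$ out-neighbours in $B$. In either case it has an out-neighbour $z\in B$ outside the copy of $T''$. Since $z$ carries $P_e$ over $Y$, we again obtain $T$. This proves (4).

The tree $T''$ is $T'$ with a directed path of length $b-1$ attached at its first vertex. Applying Corollary 8 once for each arc gives
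$$c(T'')\le c(T')+(b-1)\gamma\log k.$$
Alternatively, take $X$ from Lemma 12, embed $T'$ outside $X$, and let $S$ be the image of $T'$. This gives
$$c(T'')\le c(T')+4b+2k^{0.95}.$$
Combining each bound with (4) proves the lemma. ∎

**Proof of Theorem 3.** Fix $\varepsilon>0$ and let $k$ be large. Put $M=\max\{2,\,2C_\varepsilon\varepsilon^{-1}\log k\}$.

Start with $T$. While the current tree has more than $M$ leaves, delete either all its out-leaves or all its in-leaves, whichever are more numerous. A step that deletes $\ell$ leaves has $\ell\ge M/2$, so $C_\varepsilon\log k\le\varepsilon\ell$. We end with a tree $T_0$ that has at most $M$ leaves and, say, $k_0$ arcs. By Corollary 8,
$$c(T)\le c(T_0)+(2+2\varepsilon)(k-k_0).\tag{5}$$

Let $P$ attain the minimum in the definition of $\lambda(T)$. Let $P'=P\cap T_0$ if this is nonempty, and otherwise let $P'$ be any vertex of $T_0$. Then $P'$ is a path, and $c(P')\le2|E(P')|$ by Theorem 2.

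Build $T_0$ from $P'$ by joining each missing leaf, in turn, to the current subtree. This attaches at most $M$ paths, which are arc-disjoint from each other and from $P$. Consider one of them, of length $m$, whose block at the point of attachment has length $b$. By Lemma 13, attaching it increases $c$ by at most
$$\begin{cases}2m+\gamma k/\log^2k&\text{if }b<k/\log^3k,\\[2pt] 2m+2b+3k^{0.95}&\text{if }b\ge k/\log^3k.\end{cases}$$
The blocks in the second case have total length at most $\lambda(T)$. Since $M=O_\varepsilon(\log k)$,
$$c(T_0)\le2k_0+2\lambda(T)+O_\varepsilon(k/\log k).$$
Together with (5), this gives $c(T)<(2+3\varepsilon)k+2\lambda(T)$ for large $k$. Replacing $\varepsilon$ by $\varepsilon/3$ proves Theorem 3, and hence Theorem 1. ∎

**Remark.** The term $2\lambda(T)$ comes only from Lemma 12. Replacing $4b$ by $(2+o(1))b$ in that lemma would prove Burr's conjecture asymptotically for every oriented tree.
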